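\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\E{{\mathbf E}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\w{{\mathfrak w}}
\def\tp{{\mathsf T}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title{Large copies of spherical configurations in dense subsets of the integer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Magyar states that a dense subset of $\Z^d$ contains isometric copies of all large dilates of a given simplex, subject to a divisibility condition on the scale. Lyall and Magyar extended this to products of simplices. We prove it for every finite lattice configuration that lies on a sphere, a condition which is also necessary. The dimension depends only on the configuration, and the modulus only on the configuration and the density. For configurations that need not lie on a sphere, such as arithmetic progressions, we show that the squares of the attained scales have bounded gaps. The proof uses the energy increment and almost periodicity ideas of Tao's proof of Szemer\'edi's theorem, applied to copies sampled by rational rotations.
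\end{abstract}

\section{Introduction}

Bourgain \cite{bourgain} showed in 1986 that a measurable subset of $\R^d$ of positive upper density contains isometric copies of all large dilates of any non-degenerate simplex with at most $d$ vertices. The case of two points is due to Furstenberg, Katznelson and Weiss \cite{fkw}. This paper concerns the corresponding problem in the integer lattice.

For a finite set $P\subset\Z^m$ and a set $A\subset\Z^d$, write
$$D(A,P):=\{\lambda\in\Z_{>0}: A\hbox{ contains an isometric copy of }\sqrt\lambda\,P\}.$$
By the \emph{density} of $A$ we always mean its upper Banach density. The example $A=q\Z^d$ shows that a divisibility condition on $\lambda$ cannot be avoided. The following theorem is due to Magyar for two points and for simplices, and to Lyall and Magyar for products.

\begin{theorem}[Products of simplices]\label{known}\cite{magyar1,magyar2,lm}
Let $P\subset\Z^m$ be a Cartesian product of non-degenerate simplices, let $d$ be large depending on $P$, and let $\delta>0$. There is an integer $q\geq1$ such that $D(A,P)$ contains all sufficiently large multiples of $q^2$ whenever $A\subset\Z^d$ has density at least $\delta$.
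\end{theorem}

Examples of Bourgain \cite{bourgain} and Graham \cite{graham} show that such a statement can hold only if $P$ is \emph{spherical}, that is, contained in a sphere. We recall the argument in \S\ref{appendix}. Lyall and Magyar \cite{lm} put forward the conjecture that this is the only obstruction. They state it in $\R^d$, and establish the case of products of simplices in both $\R^d$ and $\Z^d$. To our knowledge, the only configurations for which the lattice statement was known are those covered by Theorem \ref{known} and their subsets. (See \cite{lmp26} for recent quantitative work on similar copies of simplices.)

We settle the lattice form of the conjecture, and also give a substitute for non-spherical configurations.

\begin{theorem}[Main theorem]\label{main}
Let $P\subset\Z^m$ have $k+1\geq2$ points, and let $\delta>0$. There are integers $d_0=d_0(k,m)$ and $q=q(P,\delta)\geq 1$ such that the following hold for all $d\geq d_0$ and all $A\subset\Z^d$ of density at least $\delta$.
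\begin{itemize}
\item[(i)] If $P$ is spherical, then $D(A,P)$ contains all sufficiently large multiples of $q^2$.
\item[(ii)] Whether or not $P$ is spherical, $D(A,P)$ is infinite and has bounded gaps.
\end{itemize}
\end{theorem}

For instance, (i) applies to the set of lattice points on any circle. By (ii), the squared lengths of the steps of the $(k+1)$-term progressions in $A$ have bounded gaps.

Part (i) holds in a stronger form, in which the shape of the copy varies as well as its size. If $\Sigma$ is a positive definite $m\times m$ matrix, call $P$ \emph{$\Sigma$-spherical} if $(p-c)^\tp\Sigma(p-c)$ is constant on $P$ for some $c\in\R^m$.

\begin{theorem}[Uniformity in the shape]\label{shape}
In Theorem \ref{main}, one can choose $d_0$ and $q$ so that each such $A$ has a threshold $\lambda_0=\lambda_0(A,P)$ with the following property. If $\Sigma$ is a symmetric integer matrix with least eigenvalue at least $\lambda_0$, and $P$ is $\Sigma$-spherical, then there are $x\in\Z^d$ and $Y\in\Z^{d\times m}$ with
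$$Y^\tp Y=q^2\Sigma,\qquad x+YP\subset A.$$
\end{theorem}

Taking $\Sigma$ scalar gives Theorem \ref{main}(i). Taking $P=\{0,1\}^m$ gives all boxes whose squared sides are large multiples of $q^2$, with no restriction on the ratios of the sides.

Theorem \ref{known} was proved by Fourier analysis on lattice spheres, together with a weak hypergraph regularity lemma in the case of products. For a general configuration one must deal with nilsequences. These were brought into the subject by Ziegler \cite{ziegler}, who found all large dilates of any finite configuration in every neighbourhood of a dense subset of $\R^d$, $d\geq2$. In vector spaces over large prime fields, the spherical problem was solved by Sun \cite{sun}, following a special case due to Lyall, Magyar and Parshall \cite{lmp}. Sun's proof develops higher order Fourier analysis on finite field spheres. Together with \cite{lm}, it is the closest earlier work.

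We do not develop such a theory on lattice spheres. Instead we sample copies of $P$ in a special way. A random copy is the sum of a bounded part, which is moved by independent rational rotations, and a large part, whose only purpose is to make the distances exactly right. We have no information about the distribution of the large part, so every estimate must be uniform in it.

Two ideas from Tao's quantitative ergodic proof of Szemer\'edi's theorem \cite{tao} make this possible. The first is \emph{uniform almost periodicity}: all shifts of a structured function are combinations of the same few functions, with coefficients of lower order. We use such a representation to remove the large part of the copy. The second is an energy argument that approximates a function by a structured one, with an $L^2$ tolerance fixed \emph{before} the complexity is known and a uniform error chosen \emph{afterwards}. This lets the rotations and the modulus depend on the complexity.

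The outside results we use are the multidimensional Szemer\'edi theorem \cite{fk}, the inverse theorem for the Gowers norms \cite{gtz}, standard facts on nilmanifolds and their polynomial orbits \cite{leibman,gt-orbits,gmv}, and a representation theorem for quadratic forms \cite{hkk}. Each is stated where it is needed.

\begin{remark}
Our $d_0$ is much larger than the dimensions in \cite{magyar2,lm}, and our use of compactness gives no explicit bound for $q$. Those papers therefore remain quantitatively better in the cases they cover. We do not treat measurable subsets of $\R^d$.
\end{remark}

\begin{remark}
Let $P$ be spherical and let $N$ be any modulus coprime to $q$. Apply Theorem \ref{shape} to a periodic set, with $\Sigma=\lambda I$ and $q^2\lambda\equiv1\pmod N$. It follows that every subset of $(\Z/N\Z)^d$ of density at least $\delta$ contains some $x+YP$ with $Y^\tp Y\equiv I\pmod N$. Compare \cite{sun}, where $N$ is prime.
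\end{remark}

\section{The dynamical setting}

In this section we reduce Theorems \ref{main} and \ref{shape} to a single recurrence statement. Fix $P=\{p_0,\ldots,p_k\}$ and $\delta$, and write $[N]:=\{1,\ldots,N\}$. Let $s=s(k)$ be the integer supplied by Lemma \ref{concat} below, and set
\begin{equation}\label{dim}
e:=k\max(s,3m),\qquad d_0:=2e+6m.
\end{equation}

A \emph{system} is a compact metric space $X$ with a continuous action $T$ of $\Z^d$ and an invariant Borel probability measure $\mu$. We write $T^yf:=f\circ T^y$. An \emph{extension} of $X$ is a system with a continuous, equivariant, measure-preserving map to $X$, and we identify functions on $X$ with their pull-backs. Any two extensions have a common extension, namely their relatively independent joining over $X$.

Let $A\subset\Z^d$ have density at least $\delta$. Furstenberg's correspondence principle gives a system and an indicator function $f$ with $\int f\geq\delta$, such that $\int\prod_jT^{y_j}f>0$ only if $A$ contains a translate of $\{y_0,\ldots,y_k\}$. We may restrict the action to $\Z^{d_0}$, so from now on $d=d_0$.

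Fix $\kappa\in\{0,1\}$. The value $0$ will give Theorem \ref{shape}, and the value $1$ will give Theorem \ref{main}(ii). Call a positive definite matrix $\Sigma$ \emph{admissible} if either $\kappa=0$ and $P$ is $\Sigma$-spherical, or $\kappa=1$ and $\Sigma$ is scalar. We may assume that an admissible integer matrix exists, since otherwise there is nothing to prove.

Split $\R^d$ into coordinate subspaces
$$\R^d=\Pi_1\oplus\cdots\oplus\Pi_e\oplus\Pi'\oplus\Pi^*,\qquad \dim\Pi_l=2,\quad\dim\Pi'=m,\quad\dim\Pi^*=5m.$$
A \emph{frame} is a real $d\times m$ matrix, and $\Pi^m$ denotes the space of frames with columns in $\Pi$. Let $J$ be the frame whose columns are the standard basis of $\Pi'$.

\begin{definition}[Completions]
A \emph{completion of size $M$} consists of an admissible integer matrix $\Sigma$ and a map $W\mapsto W^*$. The map is defined on tuples $W=(W_1,\ldots,W_e)$ of frames $W_l\in\Pi_l^m$ with integer entries in $[-M,M]$. We require that $W^*\in(\Pi^*)^m$, that $2W^*$ is integral, and that
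$$\sum_{l=1}^eW_l^\tp W_l+(W^*)^\tp W^*=\Sigma.$$
\end{definition}

\begin{lemma}[Existence of completions]\label{complete}
For each $M$, every admissible integer matrix with sufficiently large least eigenvalue belongs to a completion of size $M$.
\end{lemma}

This is proved in \S\ref{appendix}.

For an antisymmetric $d\times d$ matrix $S$, let $U(S):=(I-S)(I+S)^{-1}$. As $S$ runs over real antisymmetric matrices, $U(S)$ runs over a dense subset of $SO(d)$. Identify each plane $\Pi_l$ with the complex numbers, and let $V(a)$ be multiplication by $(1-ia)/(1+ia)$. For integers $a$ these are rational rotations, and $V(a)-V(a')$ is invertible if $a\neq a'$.

\begin{definition}[Random frames]\label{frames}
Fix an integer $n\geq1$ and a completion of size $M$. Choose the following uniformly and independently:
\begin{itemize}
\item an antisymmetric $S$ whose entries above the diagonal lie in $[n]$, and $a_1,\ldots,a_e\in[n]$;
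\item frames $W_l',W_l''\in\Pi_l^m$ whose $2m$ free entries lie in $[M]$, and $\tau_l\in[M]$, for each $l\in[e]$.
\end{itemize}
Put $W_l:=W_l'-W_l''$ and
\begin{equation}\label{Y}
Y:=q_nU(S)\Big(W^*+\sum_{l=1}^e\big(V(a_l)W_l+\kappa\tau_lJ\big)\Big).
\end{equation}
Here $q_n$ is the product of $2\cdot n!$, a common denominator for the possible $U(S)$, and a common denominator for the possible $V(a_l)$.
\end{definition}

On expanding \eqref{Y}, every term is an integer matrix divisible by $n!$. Also
\begin{equation}\label{gram}
Y^\tp Y=q_n^2\big(\Sigma+\kappa(\tau_1+\cdots+\tau_e)^2I\big),
\end{equation}
which is admissible. For bounded real functions on a system, define
$$\Lambda(f_0,\ldots,f_k):=\E\int\prod_{j=0}^kT^{Yp_j}f_j\,d\mu,\qquad
\underline\Lambda_n(f):=\liminf_{M\to\infty}\ \inf\Lambda(f,\ldots,f).$$
Here and below, an unlabelled $\inf$ or $\sup$ runs over the countably many completions of size $M$.

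To make $q$ independent of $A$ we work with sequences of systems. Fix a non-principal ultrafilter on the positive integers. We write $\lim_\nu$ for limits along it, and ``for most $\nu$'' means for all $\nu$ in a member of it.

\begin{theorem}[Recurrence form of the main theorem]\label{recur}
There is $c=c(P,\delta)>0$ with the following property. For any systems $X_\nu$ and measurable $f_\nu:X_\nu\to[0,1]$ with $\int f_\nu\geq\delta$, there is an $n$ such that $\lim_\nu\underline\Lambda_n(f_\nu)\geq c$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{shape} assuming Theorem \ref{recur}]
Take $\kappa=0$, and suppose that no $q$ works in Theorem \ref{shape}. Let $A_\nu$ be a counterexample for $q=\nu!$, and let $f_\nu$ correspond to $A_\nu$. Take $n$ from Theorem \ref{recur}. We can then fix $\nu$ and $M$ such that $q_n$ divides $\nu!$ and $\Lambda(f_\nu,\ldots,f_\nu)>0$ for every completion of size $M$.

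If $\Sigma$ is an admissible integer matrix with large least eigenvalue, then $(\nu!/q_n)^2\Sigma$ belongs to such a completion. By \eqref{gram}, $A_\nu$ contains some $x+YP$ with $Y^\tp Y=(\nu!)^2\Sigma$. This contradicts the choice of $A_\nu$, and proves Theorems \ref{shape} and \ref{main}(i).

Now take $\kappa=1$, and apply Theorem \ref{recur} to the constant sequence corresponding to $A$. In the same way we find $n$ and $M$ such that, for every large integer $\lambda$, the set $D(A,P)$ contains $q_n^2(\lambda+\tau^2)$ for some $\tau\in[eM]$. This proves Theorem \ref{main}(ii).
\end{proof}

\section{Overview of the argument}

Randomness will be measured by the Gowers--Host--Kra seminorm $\|f\|_{U^{s+1}}$, defined in \S\ref{box-sec}. It dominates $|\int f|$ and is unchanged on passing to an extension. Structure will be described by \emph{structured sequences} $(\phi_\nu)$, defined in \S\ref{nil-sec}. Informally, each $\phi_\nu$ is a nilsequence along almost every orbit, with complexity independent of $\nu$.

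Theorem \ref{recur} follows from three statements, which play the same roles as the three main steps of \cite{tao}.

\begin{theorem}[Generalized von Neumann theorem]\label{gvn}
There are constants $C=C(k,m)\geq1$ and $C_n=C(P,n)$ such that, for any system, any $f_0,\ldots,f_k$ with values in $[-1,1]$, and any $j$,
$$\limsup_{M\to\infty}\ \sup|\Lambda(f_0,\ldots,f_k)|^C\leq\frac Cn+C_n\|f_j\|_{U^{s+1}}.$$
\end{theorem}

\begin{theorem}[Structured sequences are recurrent]\label{nilrec}
There is $c_0=c_0(P,\delta)>0$ such that every structured sequence $(\phi_\nu)$ with values in $[0,1]$ and $\lim_\nu\int\phi_\nu>\delta/2$ satisfies
$$\liminf_{n\to\infty}\ \lim_\nu\underline\Lambda_n(\phi_\nu)\geq c_0.$$
\end{theorem}

\begin{theorem}[Structure theorem]\label{structure}
Let $f_\nu:X_\nu\to[0,1]$ be measurable, and let $\rho>0$. After passing to extensions, there is a structured sequence $(\phi_\nu)$ with values in $[0,1]$ and the following property. For every $\eta>0$ there are $[0,1]$-valued functions $\phi_\nu'$, on further extensions, with
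$$\lim_\nu\|\phi_\nu-\phi_\nu'\|_{L^2}\leq\rho,\qquad\lim_\nu\|f_\nu-\phi_\nu'\|_{U^{s+1}}\leq\eta.$$
\end{theorem}

\begin{remark}
The value of $n$ needed in Theorem \ref{nilrec} depends on $(\phi_\nu)$, and $C_n$ grows with $n$. It is therefore essential that $c_0$ does not depend on $(\phi_\nu)$, and that $(\phi_\nu)$ does not depend on $\eta$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{recur}]
Choose $0<\rho<\delta/2$ with $(k+1)\rho\leq c_0/8$, and apply Theorem \ref{structure}. Since $\eta$ is arbitrary there, $\lim_\nu\int\phi_\nu\geq\delta-\rho>\delta/2$. By Theorem \ref{nilrec} we can fix $n$ with
$$\lim_\nu\underline\Lambda_n(\phi_\nu)\geq7c_0/8,\qquad(k+1)(2C/n)^{1/C}\leq c_0/8.$$
Then choose $\eta$ with $C_n\eta\leq C/n$, and take the corresponding $\phi'_\nu$.

Replace $\phi_\nu$ by $\phi_\nu'$ in the $k+1$ arguments of $\Lambda$, one at a time. This changes $\Lambda$ by at most $(k+1)\|\phi_\nu-\phi_\nu'\|_{L^2}$. Next replace $\phi'_\nu$ by $f_\nu$, one argument at a time, using Theorem \ref{gvn}. In the limit each of these two stages costs at most $c_0/8$. The claim follows with $c:=c_0/2$.
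\end{proof}

Theorems \ref{gvn}, \ref{structure} and \ref{nilrec} are proved in \S\ref{box-sec}, \S\ref{structure-sec} and \S\ref{rec-sec} respectively.

\section{Box norms, concatenation, and the proof of Theorem \ref{gvn}}\label{box-sec}

We use the box form of the Cauchy--Schwarz inequality. Let $z_1,\ldots,z_r$ be independent random variables, and let $c_l(z_1,\ldots,z_r)$ be bounded by $1$ and not depend on $z_l$. Then
\begin{equation}\label{boxcs}
\Big|\E\,u(z_1,\ldots,z_r)\prod_{l=1}^rc_l\Big|^{2^r}\leq\E\prod_{\omega\in\{0,1\}^r}{\mathcal C}^{|\omega|}u(z_1^{\omega_1},\ldots,z_r^{\omega_r}),
\end{equation}
where $z_l^0,z_l^1$ are independent copies of $z_l$ and $\mathcal C$ is complex conjugation.

In this section a \emph{law} is a finitely supported probability measure on $\Z^d$. We write $h\sim\alpha-\alpha$ if $h$ is the difference of two independent samples of the law $\alpha$.

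\begin{definition}[Box norms]
For real bounded $f$ put $\Delta_hf:=f\cdot T^hf$. For laws $\alpha_1,\ldots,\alpha_r$ with $r\geq1$, define the non-negative quantity $\|f\|_{\alpha_1,\ldots,\alpha_r}$ by
$$\|f\|_{\alpha_1,\ldots,\alpha_r}^{2^r}:=\E_{h_i\sim\alpha_i-\alpha_i}\int\Delta_{h_1}\cdots\Delta_{h_r}f\,d\mu.$$
If $\upsilon_N$ is the uniform law on $[N]^d$, put $\|f\|_{U^{s+1}}:=\limsup_{N\to\infty}\|f\|_{\upsilon_N,\ldots,\upsilon_N}$, with $s+1$ entries.
\end{definition}

Box norms are symmetric in the laws, and for $r\geq2$ we have
\begin{equation}\label{recursion}
\|f\|^{2^r}_{\alpha_1,\ldots,\alpha_r}=\E_{h\sim\alpha_r-\alpha_r}\|\Delta_hf\|^{2^{r-1}}_{\alpha_1,\ldots,\alpha_{r-1}}.
\end{equation}
They also obey the Gowers--Cauchy--Schwarz inequality
\begin{equation}\label{gcs}
\Big|\E_{h_i\sim\alpha_i-\alpha_i}\int\prod_{\omega\in\{0,1\}^r}T^{\omega\cdot h}f_\omega\,d\mu\Big|\leq\prod_\omega\|f_\omega\|_{\alpha_1,\ldots,\alpha_r}.
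\end{equation}
Taking some of the $f_\omega$ to be $1$ shows that a box norm dominates $|\int f|$, and does not decrease when a law is added to the list.

The next lemma is a concatenation result in the sense of Tao and Ziegler \cite{tz}. The argument is due to Kuca \cite{kuca}; see also \cite{kkl}. We include it since we need it for arbitrary laws.

\begin{lemma}[Concatenation]\label{concat}
For each $k$ there are $s\geq1$ and $C\geq1$ with the following property. Let $(\alpha_1,\ldots,\alpha_k)$ be a random tuple of laws taking finitely many values. From independent copies of this tuple one can form, by a rule depending only on $k$, a random tuple $(\alpha_1',\ldots,\alpha'_{s+1})$ such that
$$\big(\E\|f\|_{\alpha_1,\ldots,\alpha_k}\big)^C\leq\E\|f\|_{\alpha_1',\ldots,\alpha_{s+1}'}\qquad\hbox{whenever }|f|\leq1.$$
Each $\alpha'_b$ is a convolution of at least $2k$ independent copies of a single $\alpha_i$.
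\end{lemma}

\begin{proof}
Let $(\alpha,\beta_1,\ldots,\beta_r)$ be a random tuple of laws, and let tildes denote an independent copy. We claim that
\begin{equation}\label{move}
\big(\E\|f\|_{\alpha,\beta_1,\ldots,\beta_r}^{2^{r+1}}\big)^2\leq\E\|f\|^2_{\alpha*\tilde\alpha,\beta_1,\ldots,\beta_r,\tilde\beta_1,\ldots,\tilde\beta_r}.
\end{equation}
Expand the norm on the left, and apply Cauchy--Schwarz in $L^2(\mu)$ to remove the unshifted copy of $f$. This bounds the left side by
$$\E\int T^hf\,T^{\tilde h}f\prod_{\omega\in\{0,1\}^r\setminus\{0\}}T^{\omega\cdot y}(\Delta_hf)\,T^{\omega\cdot\tilde y}(\Delta_{\tilde h}f)\,d\mu,$$
where $h\sim\alpha-\alpha$ and $y_i\sim\beta_i-\beta_i$, and likewise with tildes. Given the laws, $\tilde h-h$ is the difference of two independent samples of $\alpha*\tilde\alpha$. If $r=0$ this proves \eqref{move}. If $r\geq1$, then \eqref{gcs} bounds the average in $y,\tilde y$ by $\|\Delta_{\tilde h-h}f\|_{\beta_1,\ldots,\tilde\beta_r}$, and \eqref{move} follows from H\"older's inequality and \eqref{recursion}.

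All quantities here lie in $[0,1]$, so by Jensen's inequality we may move powers through expectations at the cost of increasing $C$. In particular, \eqref{move} may be applied to a list containing additional deterministic laws, without duplicating them. To do so, remove those laws by \eqref{recursion}, apply \eqref{move} to the resulting derivatives of $f$, and restore them.

Now consider lists built from independent copies $\alpha^{(1)},\alpha^{(2)},\ldots$ of the given tuple. Each entry is either a \emph{single} $\alpha_i^{(b)}$ or a \emph{pair} $\alpha_i^{(b)}*\alpha_i^{(b')}$ with $b\neq b'$. Start with the $k$ singles of $\alpha^{(1)}$. Suppose that copy $b$ occurs in $u\geq1$ singles. Condition on the other copies and apply \eqref{move}, taking $\alpha$ to be one of those singles and the $\beta_i$ to be all other entries involving copy $b$.

The new list has the same form. Copy $b$ and the new copy each occur in $u-1$ singles, and the other copies keep their numbers of singles. Hence after $2^k-1$ steps every entry is a pair. Regard the resulting list as a new random tuple and repeat, for $\lceil\log_22k\rceil$ rounds in all. If the final list has only one entry, repeat that entry so that $s\geq1$.
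\end{proof}

Note that $s$ does not depend on $d$, so \eqref{dim} is not circular.

\begin{proof}[Proof of Theorem \ref{gvn}]
By relabelling we may take $j=0$. Divide $[e]$ into equal parts $I_1,\ldots,I_k$, and put $E_i:=\bigoplus_{l\in I_i}\Pi_l$. By \eqref{dim}, $2k\dim E_i=4e\geq d$.

Condition on $S$, $W$ and the $\tau_l$. Then $Y=Y^*+Y_1+\cdots+Y_k$, where $Y^*$ is fixed and the matrices $Y_i:=q_nU(S)\sum_{l\in I_i}V(a_l)W_l$ are independent. Shift the integrand in $\Lambda$ by $-\sum_iY_ip_i$. For $1\leq i\leq k$, the factor involving $f_i$ then does not depend on $Y_i$. By \eqref{boxcs}, Jensen's inequality and the invariance of $\mu$,
$$|\Lambda(f_0,\ldots,f_k)|^{2^k}\leq\E\int\Delta_{h_1}\cdots\Delta_{h_k}f_0\,d\mu,$$
where
$$h_i:=q_nU(S)\sum_{l\in I_i}\big(V(a_l^1)-V(a_l^0)\big)W_l(p_0-p_i).$$
The completion no longer appears.

Fix $\sigma:=(S,a^0,a^1)$. Since $W_l=W_l'-W_l''$, the $h_i$ are independent and $h_i\sim\alpha_i-\alpha_i$. Here $\alpha_i$ is the image of the uniform measure on a cube of side $M$ under an integer linear map depending on $\sigma$, $n$ and $P$. Thus
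$$|\Lambda(f_0,\ldots,f_k)|^{2^k}\leq\E_\sigma\|f_0\|_{\alpha_1,\ldots,\alpha_k}.$$
If $a^0_l\neq a^1_l$ for all $l$, the linear map defining $\alpha_i$ has real range $U(S)E_i$, because $p_0\neq p_i$.

Apply Lemma \ref{concat}. Each $\alpha_b'$ is again the image of the uniform measure on a cube of side $M$ under an integer linear map. There exist $2k$ rotations of $E_i$ which span $\R^d$. Since the $U(S)$ are dense in $SO(d)$, the spaces $U(S_1)E_i,\ldots,U(S_{2k})E_i$ span $\R^d$ unless a fixed non-zero polynomial in $S_1,\ldots,S_{2k}$ vanishes. So with probability $1-O_{k,m}(1/n)$, all $s+1$ maps have rank $d$.

In that event each $\alpha_b'$ gives mass at most $M^{-d}$ to each point, and is supported in a cube of side $N=O_{P,n}(M)$. It is therefore at most $O_{P,n}(1)$ times a translate of $\upsilon_N$. The integrand in \eqref{recursion} is non-negative, so we may replace the laws by $\upsilon_N$ one at a time. This gives
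$$\|f_0\|_{\alpha'_1,\ldots,\alpha'_{s+1}}\leq C_n\|f_0\|_{\upsilon_N,\ldots,\upsilon_N}.$$
Let $M\to\infty$.
\end{proof}

\section{Nilfunctions and almost periodicity}\label{nil-sec}

A \emph{nilmanifold of degree $s$} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, together with a filtration
$$G=G_0=G_1\supset G_2\supset\cdots\supset G_{s+1}=\{1\},\qquad[G_i,G_j]\subset G_{i+j},$$
by connected rational subgroups. Rationality refers to the $\Q$-span $\g_\Q$ of $\log\Gamma$ in the Lie algebra $\g$.

A \emph{polynomial sequence} is a map $g:\Z^D\to G$ such that $\log g$ is a polynomial whose homogeneous part of degree $i$ takes values in $\g_i$. By the Baker--Campbell--Hausdorff formula this agrees with the definition in \cite{gt-orbits}. Polynomial sequences form a shift-invariant group, in which the $\Gamma$-valued ones are cocompact.

\begin{definition}[Nilfunctions]
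A \emph{type} is a nilmanifold $G/\Gamma$ of degree $s$ with a continuous function $F:G/\Gamma\to\R$. A \emph{nilsequence} of this type is a function $x\mapsto F(g(x)\Gamma)$ with $g$ a polynomial sequence. A measurable function $\phi$ on a system is a \emph{nilfunction} of this type if $x\mapsto\phi(T^x\xi)$ is such a nilsequence for almost every point $\xi$. A \emph{structured sequence} is a sequence of nilfunctions $\phi_\nu$, on systems $X_\nu$, all of one type.
\end{definition}

By taking products of nilmanifolds, one sees that a continuous function of finitely many structured sequences is structured.

\begin{theorem}[Inverse theorem]\label{gtz}\cite{gtz}
For each $\eta>0$ there are $c>0$ and finitely many types, each with $|F|\leq1$, such that the following holds. If $u:\Z\to[-1,1]$ is supported on $[N]$ and
$$\sum_{x,h_1,\ldots,h_{s+1}}\ \prod_{\omega\in\{0,1\}^{s+1}}u(x+\omega\cdot h)\geq\eta N^{s+2},$$
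then $|\sum_xu(x)\psi(x)|\geq cN$ for a nilsequence $\psi$ of one of these types.
\end{theorem}

In \cite{gtz} the functions $F$ are complex valued with bounded Lipschitz norm. The form above follows by taking real and imaginary parts and using the Arzel\`a--Ascoli theorem.

The theorem also holds on $[N]^d$, with $N^d$ in place of $N$ in the two inequalities. Indeed, the linear map $x\mapsto\sum_ix_i(2N)^{i-1}$ embeds $[N]^d$ in $[(2N)^d]$ and induces a bijection between parallelepipeds in $[N]^d$ and in its image.

Finally, we can replace the finitely many functions $F_1,\ldots,F_K$ by the single function $K^{-1}\sum_bF_b(y_b)\cos2\pi t_b$, on the product of their nilmanifolds with $(\R/\Z)^K$. So one type suffices, its nilsequences include $0$, and the absolute value can be dropped.

\begin{lemma}[Non-uniform functions correlate with nilfunctions]\label{inverse}
For each $\eta>0$ there are $c>0$ and a type with the following property. If $f:X\to[-1,1]$ has $\|f\|_{U^{s+1}}>\eta$, then some extension of $X$ carries a nilfunction $\psi$ of this type with $|\psi|\leq1$ and $\int f\psi\geq c$.
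\end{lemma}

\begin{proof}
Put $\eta':=\eta^{2^{s+1}}$. Take $N$ with $\|f\|_{\upsilon_N,\ldots,\upsilon_N}>\eta$, and let $B:=[(s+2)N]^d$. For $\xi\in X$ let $u_\xi(y):=f(T^y\xi){\bf 1}_B(y)$. Consider
$$\E_{x\in[N]^d}\ \E_{h_i^0,h_i^1\in[N]^d}\prod_{\omega\in\{0,1\}^{s+1}}u_\xi\Big(x+\sum_ih_i^{\omega_i}\Big).$$
Its integral in $\xi$ exceeds $\eta'$, so it is at least $\eta'/2$ on a set of measure at least $\eta'/2$.

The inner average is non-negative, so we may extend the sum in $x$ to $\Z^d$. Using non-negativity as in \eqref{recursion}, we may then bound the law of each $h_i^1-h_i^0$ in turn by $N^{-d}$ times counting measure. Thus the inverse theorem applies to $u_\xi$ for these $\xi$.

Let $\mathcal N\subset[-1,1]^{\Z^d}$ be the set of nilsequences of the resulting type. It is compact and shift-invariant. We obtain $\psi_\xi\in\mathcal N$, taken to be $0$ for the remaining $\xi$, with
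$$\int\E_{y\in B}f(T^y\xi)\psi_\xi(y)\,d\mu(\xi)\geq c,$$
where $c>0$ depends only on $\eta,s,d$. The choice can be made measurable by using a finite net for the restrictions of $\mathcal N$ to $B$.

Take the distribution of $(T^y\xi,\psi_\xi(\cdot+y))$ on $X\times\mathcal N$, with $y$ uniform in $B$. Pass to a weak limit as $N\to\infty$. The limit is invariant and has first marginal $\mu$. On this extension, evaluation of the second coordinate at $0$ is the required nilfunction. The correlation passes to the limit because the first marginal is always $\mu$, so $f$ may be approximated in $L^1(\mu)$ by continuous functions.
\end{proof}

We next give our version of Tao's representation of the shifts of an almost periodic function \cite[\S5]{tao}. On a nilmanifold $H/\Gamma$ of degree $t$, say that a complex function $F$ has \emph{vertical character} $\chi$ if $F(uy)=\chi(u)F(y)$ for all $u\in H_t$. Here $\chi$ is a character of the torus $H_t/(H_t\cap\Gamma)$.

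\begin{lemma}[Uniform almost periodicity]\label{uap}
Let $H/\Gamma$ have degree $t$, let $F$ be continuous with vertical character $\chi$, and let $\eta>0$. There are continuous $F_1,\ldots,F_K$ with vertical character $\chi$ and the following property. For every polynomial sequence $h:\Z^D\to H$ and every $z^*\in\Z^D$, there are functions $c_{b,l}(z_1,\ldots,z_t)$, bounded by $1$ and not depending on $z_l$, such that
$$\Big|F\big(h(z^*+z_1+\cdots+z_t)\Gamma\big)-\sum_{b=1}^KF_b\big(h(z_1+\cdots+z_t)\Gamma\big)\prod_{l=1}^tc_{b,l}\Big|\leq\eta$$
for all $z_1,\ldots,z_t\in\Z^D$.
\end{lemma}

\begin{proof}
We use the constraint satisfied by parallelepipeds, much as in \cite[\S11]{gt-linear}. Let $\Omega\subset(H/\Gamma)^{\{0,1\}^{t+1}}$ be the Host--Kra cube space. It has the following standard properties \cite[Appendix A]{gmv}:
\begin{itemize}
\item it is compact, and contains $(h(\omega_0z^*+\omega_1z_1+\cdots+\omega_tz_t)\Gamma)_\omega$;
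\item it is preserved when both ends of one edge are multiplied by the same element of $H_t$;
\item each coordinate of a point of $\Omega$ is determined by the others.
\end{itemize}
Let $\Omega'$ be the projection of $\Omega$ omitting the vertex $(1,1,\ldots,1)$. By compactness the omitted coordinate is a continuous function $\Psi$ on $\Omega'$. The vertical torus acts on $\Omega'$ through the coordinate $(0,1,\ldots,1)$, and $F\circ\Psi$ transforms by $\chi$ under this action.

By the Stone--Weierstrass theorem, $F\circ\Psi$ is within $\eta$ of a finite sum of products of continuous functions of single coordinates. Average this approximation against $\overline\chi$ over the torus. The error remains at most $\eta$, and the factors $F_b$ at $(0,1,\ldots,1)$ now have vertical character $\chi$. Rescale so that all other factors are bounded by $1$. Each of the other vertices has $\omega_l=0$ for some $1\leq l\leq t$, so the other factors can be grouped into the $c_{b,l}$.
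\end{proof}

\section{The energy argument}\label{structure-sec}

With an ultrafilter available, the energy increment argument of \cite[\S\S7--8]{tao} can be phrased as a minimization.

\begin{proof}[Proof of Theorem \ref{structure}]
For a structured sequence $\phi=(\phi_\nu)$ on extensions of the $X_\nu$, put
$${\mathcal E}(\phi):=\lim_\nu\|f_\nu-\phi_\nu\|_{L^2}^2.$$
Let ${\mathcal E}_*$ be the infimum over all types, extensions and sequences. Truncating $\phi$ to $[0,1]$ keeps it structured and does not increase $\mathcal E$. So we can choose a $[0,1]$-valued $\phi$ with ${\mathcal E}(\phi)\leq{\mathcal E}_*+\rho^2/4$.

Given $\eta$, take $c$ from Lemma \ref{inverse}. Choose a $[0,1]$-valued structured sequence $\phi'$ with ${\mathcal E}(\phi')<{\mathcal E}_*+\min(\rho^2/4,c^2)$, and pass to common extensions. The average of $\phi$ and $\phi'$ is structured, so the parallelogram law gives
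$$\lim_\nu\|\phi_\nu-\phi_\nu'\|_{L^2}^2=2{\mathcal E}(\phi)+2{\mathcal E}(\phi')-4{\mathcal E}\Big(\frac{\phi+\phi'}2\Big)\leq\rho^2.$$

Suppose that $\lim_\nu\|f_\nu-\phi'_\nu\|_{U^{s+1}}>\eta$. Lemma \ref{inverse} then gives a structured sequence $\psi$, on further extensions, with $|\psi_\nu|\leq1$ and $\int(f_\nu-\phi_\nu')\psi_\nu\geq c$ for most $\nu$. Hence
$${\mathcal E}(\phi'+c\psi)\leq{\mathcal E}(\phi')-c^2<{\mathcal E}_*,$$
which is impossible.
\end{proof}

\section{Polynomial identities on spherical configurations}\label{sphere-sec}

This section contains the only use of sphericity. We show that a polynomial identity which holds after differentiation in mutually orthogonal directions holds on every admissible copy of $P$.

Let $Q$ be a homogeneous polynomial map of degree $i\in[s]$ from $\R^d$ to a finite-dimensional real vector space. For a vector $x$ and a frame $Y$, put
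\begin{equation}\label{R}
R(x,Y):=\big(Q(x+Yp_j)\big)_{j=0}^k.
\end{equation}
Let $\tilde R$ be the symmetric $i$-linear map with $\tilde R(z,\ldots,z)=R(z)$. Choose ${\mathcal I}\subset[e]$ of size $i$, and let $\w(Q)$ be the span of the vectors
\begin{equation}\label{w}
\tilde R\big((x_l,UY_l)_{l\in\mathcal I}\big),\qquad U\in SO(d),\quad x_l\in\R^d,\quad Y_l\in\Pi_l^m+\kappa\R J.
\end{equation}
The span does not depend on $\mathcal I$, since the planes can be permuted by rotations fixing $J$.

The span is also unchanged if we allow only rational $x_l,Y_l$ and only $U=U(S)$ with $S$ integral. Indeed, a linear functional vanishing on those vectors vanishes for all real $x_l,Y_l,S$, since it gives a rational function of these variables. It then vanishes for all $U$ by density. In particular, $\w(Q)$ is a rational subspace if $Q$ has rational coefficients.

\begin{lemma}[Orthogonal derivatives suffice]\label{sphere}
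If $Y^\tp Y$ is admissible, then $R(x,Y)\in\w(Q)$ for every $x\in\R^d$.
\end{lemma}

\begin{proof}
If $\kappa=1$, then $Y=\tau UJ$ for some real $\tau$ and some $U\in SO(d)$. So $R(x,Y)$ is itself of the form \eqref{w}.

Let $\kappa=0$, and take a linear functional vanishing on $\w(Q)$. Its composition with $R$ has the form $\sum_jQ_j(x+Yp_j)$, where the $Q_j$ are real homogeneous polynomials of degree $i$. We must show that this sum is zero.

Let $0\leq l\leq i$, let $u_1,\ldots,u_l\in\R^d$ be orthonormal, and let $w_1,\ldots,w_l\in\R^m$. In \eqref{w} we may take $l$ of the arguments to be $(0,u_bw_b^\tp)$ and the others to be $(x,0)$. This gives
$$\sum_j\Big(\prod_{b=1}^lw_b\cdot p_j\Big)\partial_{u_1}\cdots\partial_{u_l}Q_j=0.$$
Combining this with derivatives of the same identities for smaller $l$, we obtain $\sum_j\pi(p_j)\partial_{u_1}\cdots\partial_{u_l}Q_j=0$ for every polynomial $\pi$ of degree at most $l$.

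The products $\prod_b(u_b\cdot\zeta)$ are harmonic in $\zeta$, and they span a non-zero $O(d)$-invariant space. The homogeneous harmonic polynomials of degree $l$ form an irreducible representation of $O(d)$. Hence
\begin{equation}\label{harmonic}
\sum_j\pi(p_j)\,Z(\partial)Q_j=0
\end{equation}
whenever $Z$ is homogeneous and harmonic of degree $l$, and $\deg\pi\leq l$.

Expanding a power in Gegenbauer polynomials gives an identity
$$\frac{(y\cdot\zeta)^t}{t!}=\sum_{l+2b=t}c_{l,b}|y|^{2b}|\zeta|^{2b}Z_l(y,\zeta),$$
with constants $c_{l,b}$. The zonal harmonic $Z_l(y,\zeta)$ is a polynomial which is homogeneous of degree $l$ in each variable and harmonic in $\zeta$.

By admissibility, there is $c\in\R^m$ such that the vectors $y_j:=Y(p_j-c)$ all have the same length $r$. Writing $\nabla^2$ for the Laplacian, Taylor's formula gives
$$\sum_jQ_j(x+y_j)=\sum_{l+2b\leq i}c_{l,b}\,r^{2b}(\nabla^2)^b\sum_jZ_l(y_j,\partial)Q_j(x).$$
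Each inner sum vanishes by \eqref{harmonic}, because $Z_l(Y(p-c),\zeta)$ has degree at most $l$ in $p$. Replacing $x$ by $x+Yc$ finishes the proof.
\end{proof}

\section{Equidistribution along random frames}

We need two facts about a polynomial sequence $g:\Z^D\to G$ and a continuous function $F$ on a nilmanifold $G/\Gamma$.
\begin{itemize}
\item[(A)] The averages of $F(g(v)\Gamma)$ converge along every F{\o}lner sequence in $\Z^D$, to a common limit ${\bf M}_vF(g(v)\Gamma)$. This is due to Leibman \cite{leibman}.
\item[(B)] Given $G/\Gamma$, $D$, $F$ and $\eta>0$, there is a finite set of non-trivial horizontal characters with the following property. If $|{\bf M}_vF(g(v)\Gamma)-\int F|>\eta$, then one of them is constant on $g(\Z^D)$.
\end{itemize}
A horizontal character is a continuous homomorphism $G\to\R/\Z$ which annihilates $\Gamma$. Fact (B) follows from the quantitative Leibman theorem of Green and Tao \cite[Theorem 8.6, and erratum]{gt-orbits}, applied on cubes $[N]^D$ with $N\to\infty$.

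Call a sequence $\theta^{(\nu)}\in\R^B$ \emph{irrational} if, for each non-zero $u\in\Q^B$, we have $u\cdot\theta^{(\nu)}\notin\Z$ for most $\nu$.

\begin{lemma}[Irrational orbits]\label{irr}
Let $X_1,\ldots,X_B:\Z^D\to\g_\Q$ be polynomial maps vanishing at $0$. Let $L$ be the connected subgroup whose Lie algebra is generated by their values. If $\theta^{(\nu)}$ is irrational and $F$ is continuous, then
$$\lim_\nu{\bf M}_vF\Big(\exp\Big(\sum_b\theta_b^{(\nu)}X_b(v)\Big)\Gamma\Big)=\int_{L/(L\cap\Gamma)}F.$$
\end{lemma}

\begin{proof}
The group $L$ is rational. All the sequences in question are polynomial for one rational filtration of $L$, obtained by repeating each term of its lower central series enough times.

If the conclusion fails, then by (B) a single non-trivial horizontal character of $L$ annihilates the sequence for most $\nu$. Its derivative $\chi_*$ is a non-zero rational Lie algebra homomorphism to $\R$. So there is $v$ for which the rational vector $u:=(\chi_*X_b(v))_b$ is non-zero. But $u\cdot\theta^{(\nu)}\in\Z$ for most $\nu$, a contradiction.
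\end{proof}

We now supplement the random frame $Y$ by a random translation $x:=q_n(x_1+\cdots+x_e)$. The $x_l$ are uniform in $[M]^d$, and are independent of each other and of the variables in Definition \ref{frames}.

\begin{proposition}[Nilsequences do not distinguish scales]\label{equi}
Fix a type $(G/\Gamma,F)$ and polynomial sequences $g_\nu:\Z^d\to G$. There is a number $\Phi$ such that, for every integer $r\geq1$,
$$\lim_{n\to\infty}\ \lim_\nu\ \limsup_{M\to\infty}\ \sup\Big|\E\prod_{j=0}^kF\big(g_\nu(rx+rYp_j)\Gamma\big)-\Phi\Big|=0.$$
\end{proposition}

\begin{proof}
{\bf Step 1: removing the rational part.}
Write $g_\nu(0)=u_\nu\gamma_\nu$, with $u_\nu$ in a fixed compact set and $\gamma_\nu\in\Gamma$. Replace $g_\nu$ by $u_\nu^{-1}g_\nu\gamma_\nu^{-1}$, and $F$ by the uniform limit $\lim_\nu F(u_\nu\,\cdot)$. Thus we may assume $g_\nu(0)=1$.

Let ${}^*\R$ and ${}^*\Z$ be the ultrapowers of $\R$ and $\Z$. Choose a decomposition of $\Q$-vector spaces
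$${}^*\R={\mathcal V}\oplus\Q\cdot{}^*\Z.$$
Let $\mathfrak p$ be the space of rational polynomial maps $\Q^d\to\g_\Q$ which have no constant term and whose part of degree $i$ takes values in $\g_i$. It is a finite-dimensional Lie algebra, graded by degree.

The sequence $\log g_\nu$ defines an element of ${}^*\R\otimes\mathfrak p$. We can write this element as $\log(\exp X\exp X')$, with $X\in{\mathcal V}\otimes\mathfrak p$ and $X'\in(\Q\cdot{}^*\Z)\otimes\mathfrak p$. Indeed, the part of degree $i$ of this expression is $X_i+X_i'$ plus brackets of parts of lower degree, so we can solve for $X_i,X_i'$ successively.

The set $\log\Gamma$ contains a lattice of $\g$. Since $X'$ has bounded denominators and no constant term, there is a positive integer $q'$ such that $\exp X'_\nu(y)\in\Gamma$ for all $y\in q'\Z^d$ and most $\nu$. For $n\geq q'$, all the points $rx+rYp_j$ lie in $q'\Z^d$. We may therefore discard $X'$.

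Choosing a basis for the $\Q$-span of the coefficients of $X$, we may now assume that
$$g_\nu(y)=\exp\sum_{b=1}^B\theta_b^{(\nu)}\sum_{i=1}^sQ_{b,i}(y).$$
Here $Q_{b,i}$ is a fixed rational homogeneous polynomial map of degree $i$ into $\g_i$. The sequence $\theta^{(\nu)}$ is irrational, because its coordinates are linearly independent elements of $\mathcal V$.

{\bf Step 2: the limiting nilmanifold.}
Define $R_{b,i}$ from $Q_{b,i}$ by \eqref{R}, and let $\w_i:=\sum_b\w(Q_{b,i})\subset\g_i^{k+1}$. Give the elements of $\w_i$ weight $i$. Let $\h_i$ be the span of all iterated brackets of such elements with total weight at least $i$, including the elements themselves. These spaces are rational, and satisfy $[\h_i,\h_j]\subset\h_{i+j}$ and $\h_{s+1}=0$. So $H:=\exp\h_1$ and $\Gamma_H:=H\cap\Gamma^{k+1}$ define a nilmanifold of degree $s$.

Choose rational projections $\pi_i:\g^{k+1}\to\w_i$, and put
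$$R_b^\flat:=\sum_{i=1}^s\pi_iR_{b,i},\qquad h_\nu(z):=\exp\sum_b\theta_b^{(\nu)}R_b^\flat(z).$$
Then $h_\nu$ is a polynomial sequence from $\Z^d\times\Z^{d\times m}$ to $H$. By \eqref{gram} and Lemma \ref{sphere}, every value of our random pair $(x,Y)$ satisfies
$$\big(g_\nu(rx+rYp_j)\big)_{j=0}^k=h_\nu(rx,rY).$$
We shall prove the proposition with $\Phi:=\int_{H/\Gamma_H}F^{\otimes(k+1)}$, which does not depend on $r$.

Apply Fourier expansion on the successive vertical tori. It shows that every continuous function on $H/\Gamma_H$ is uniformly approximable by a constant plus a finite sum of continuous functions $F'$ of the following kind: for some $t\in[s]$, the function $F'$ is defined on $H/H_{t+1}\Gamma_H$ and has a non-trivial vertical character $\chi$ there. Such functions have mean zero. So it suffices to show that
\begin{equation}\label{target}
\lim_{n\to\infty}\ \lim_\nu\ \limsup_{M\to\infty}\ \sup\big|\E F'(h_\nu(rx,rY)\Gamma_H)\big|=0.
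\end{equation}
From now on we work modulo $H_{t+1}$, without changing notation.

{\bf Step 3: removing the completion.}
Condition on everything except the variables $(x_l,a_l,\tau_l)$ with $l\leq t$. Then $(rx,rY)=z^*+z_1+\cdots+z_t$, where $z^*$ is fixed and the $z_l$ are independent. Only $z^*$ involves the completion.

Let $\eta>0$, and let $F_1,\ldots,F_K$ be given by Lemma \ref{uap} for $F'$. Apply \eqref{boxcs} and then average over the conditioning. This gives
\begin{equation}\label{cube}
\big|\E F'(h_\nu(rx,rY)\Gamma_H)\big|\leq\eta+\sum_{c=1}^K\Big(\E_\sigma\E_v\prod_{\omega\in\{0,1\}^t}{\mathcal C}^{|\omega|}F_c\Big(h_\nu\Big(\sum_{l=1}^tz_l^{\omega_l}\Big)\Gamma_H\Big)\Big)^{2^{-t}},
\end{equation}
where, for $\epsilon=0,1$,
\begin{equation}\label{z}
z_l^\epsilon:=rq_n\Big(x_l^\epsilon,\ U(S)\big(V(a_l^\epsilon)W_l+\kappa\tau_l^\epsilon J\big)\Big).
\end{equation}
Here $\sigma=(S,a^0,a^1)$ ranges over a cube of side $n$, and $v=(x^0,x^1,\tau^0,\tau^1,W',W'')$ ranges over a cube of side $M$. The right side of \eqref{cube} does not depend on the completion.

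Fix $c$, and put ${\bf F}:=\bigotimes_\omega{\mathcal C}^{|\omega|}F_c$. For any integer point $\sigma$, let ${\mathfrak l}(\sigma)$ be the Lie algebra generated by the vectors
\begin{equation}\label{gen}
\Big(R_b^\flat\Big(\sum_{l=1}^tz_l^{\omega_l}\Big)\Big)_{\omega\in\{0,1\}^t},
\end{equation}
as $b$ and $v$ vary. A polynomial map has the same span on integer points as on real points, so we may let $v$ be real. In particular, ${\mathfrak l}(\sigma)$ is unchanged if the factor $rq_n$ in \eqref{z} is replaced by any other positive number.

Let ${\mathcal J}(\sigma)$ be the integral of $\bf F$ over the subnilmanifold corresponding to ${\mathfrak l}(\sigma)$. By Lemma \ref{irr}, the average over $v$ in \eqref{cube} becomes ${\mathcal J}(\sigma)$ after taking $M\to\infty$ and then $\lim_\nu$. Since $\eta$ is arbitrary, \eqref{target} will follow if $\E_\sigma{\mathcal J}(\sigma)\to0$ as $n\to\infty$.

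{\bf Step 4: averaging over the rotations.}
Replace the factor $rq_n$ in \eqref{z} by the positive integer $\det(I+S)\prod_{l,\epsilon}(1+(a_l^\epsilon)^2)$. The $z_l^\epsilon$ are now integer polynomials in $(\sigma,v)$. Also replace $\theta^{(\nu)}$ by a constant irrational sequence. By Lemma \ref{irr}, the mean over $v$ is still ${\mathcal J}(\sigma)$.

Now apply Lemma \ref{irr} jointly in $(\sigma,v)$. By (A) we may average over boxes whose side in $v$ grows as fast as we like with $n$. It follows that
\begin{equation}\label{joint}
\lim_{n\to\infty}\E_\sigma{\mathcal J}(\sigma)=\int_{L/(L\cap\Gamma_H^{2^t})}{\bf F},
\end{equation}
where the Lie algebra $\mathfrak l$ of $L$ is generated by all the ${\mathfrak l}(\sigma)$.

It remains to show that this integral vanishes. Write $\chi(\exp X)=\exp(2\pi i\chi_*X)$ for $X\in\h_t$. Since $\chi_*\neq0$, there is an iterated bracket ${\mathcal B}(w_1,\ldots,w_u)$ with
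$$w_\beta\in\w_{i_\beta},\qquad i_1+\cdots+i_u=t,\qquad\chi_*{\mathcal B}(w_1,\ldots,w_u)\neq0.$$
Partition $[t]$ into sets ${\mathcal I}_\beta$ of sizes $i_\beta$. By multilinearity and the discussion following \eqref{w}, we may assume that
$$w_\beta=\tilde R_{b_\beta,i_\beta}\big((y_l,U(S_\beta)Y_l)_{l\in{\mathcal I}_\beta}\big),$$
with $S_\beta$ integral, $y_l\in\R^d$ and $Y_l\in\Pi_l^m+\kappa\R J$.

For each $\beta$ separately, take $S=S_\beta$, $a^0_l=0$ and $a_l^1=1$. Since $V(1)-V(0)$ is invertible, there is a real $v$ with
$$z_l^1-z_l^0=(y_l,U(S_\beta)Y_l)\qquad\hbox{for all }l\in{\mathcal I}_\beta.$$
Multiply the coordinates of $v$ with index $l$ by a real variable $\lambda_l$, and extract the coefficient of $\prod_{l\in{\mathcal I}_\beta}\lambda_l$ from \eqref{gen} with $b=b_\beta$. The projection $\pi_{i_\beta}$ fixes vectors of the form \eqref{w}, so we find that
$${\bf w}_\beta:=\Big(\tilde R_{b_\beta,i_\beta}\big((z_l^{\omega_l})_{l\in{\mathcal I}_\beta}\big)\Big)_\omega\in\mathfrak l.$$

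Therefore ${\bf w}:={\mathcal B}({\bf w}_1,\ldots,{\bf w}_u)$ lies in $\mathfrak l$, and all its coordinates lie in $\h_t$. The sets ${\mathcal I}_\beta$ partition $[t]$, so multilinearity gives
$$\sum_\omega(-1)^{|\omega|}{\bf w}(\omega)=(-1)^t{\mathcal B}(w_1,\ldots,w_u).$$
The functional $\chi_*$ is non-zero on the right side. Hence, for a suitable real $\lambda$, left translation by $\exp(\lambda{\bf w})\in L$ multiplies $\bf F$ by a constant other than $1$. By the invariance of Haar measure, the integral in \eqref{joint} is zero.
\end{proof}

\section{Recurrence for nilfunctions}\label{rec-sec}

The multidimensional Szemer\'edi theorem provides many copies of $P$ at one of boundedly many multiples of a given scale. Proposition \ref{equi} transfers this bound to the given scale.

\begin{proof}[Proof of Theorem \ref{nilrec}]
By \cite{fk}, there is $r_0=r_0(P,\delta)$ such that every subset of $[r_0]^m$ of density at least $\delta/8$ contains some $a+rP$ with $a\in\Z^m$ and $r\in[r_0]$.

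Let $0\leq\phi\leq1$ with $\int\phi\geq\delta/2$, and let $Y$ be any integer frame. The set $\{\phi\geq\delta/4\}$ has measure at least $\delta/4$. So for $\xi$ in a set of measure at least $\delta/8$, the set $\{a\in[r_0]^m:\phi(T^{Ya}\xi)\geq\delta/4\}$ has density at least $\delta/8$. Pigeonholing over the possible $(a,r)$ gives
\begin{equation}\label{sz}
\E_{r\in[r_0]}\int\prod_{j=0}^kT^{rYp_j}\phi\,d\mu\geq c_0
\end{equation}
for some $c_0=c_0(P,\delta)>0$.

Now let $(\phi_\nu)$ be as in the theorem. For $\xi\in X_\nu$, put
$$\Theta_{\nu,n}(\xi):=\limsup_{M\to\infty}\ \sup\ \max_{r\in[r_0]}\Big|\E\prod_j\phi_\nu(T^{rx+rYp_j}\xi)-\E\prod_j\phi_\nu(T^{x+Yp_j}\xi)\Big|.$$
This is measurable and lies in $[0,1]$. Integration in $\xi$ removes the translation $x$. So \eqref{sz} and Fatou's lemma show that, for most $\nu$,
$$\underline\Lambda_n(\phi_\nu)\geq c_0-\int\Theta_{\nu,n}.$$
It remains to prove that $\lim_\nu\int\Theta_{\nu,n}\to0$ as $n\to\infty$.

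Let $X_\nu'\subset X_\nu$ be a set of full measure on whose orbits $\phi_\nu$ is a nilsequence of the given type. For any points $\xi_\nu\in X_\nu'$, Proposition \ref{equi} gives
\begin{equation}\label{pointwise}
\lim_{n\to\infty}\lim_\nu\Theta_{\nu,n}(\xi_\nu)=0.
\end{equation}
Let ${\mathsf m}_\nu$ be the distribution of $\Theta_\nu:=(\Theta_{\nu,n})_{n\geq1}$ on the compact metrizable space $[0,1]^{\bf N}$. Let ${\mathsf m}:=\lim_\nu{\mathsf m}_\nu$ in the weak topology.

Suppose that $y=(y_n)$ lies in the support of $\mathsf m$. Each neighbourhood of $y$ then meets $\Theta_\nu(X_\nu')$ for most $\nu$. Choose $\xi_\nu\in X_\nu'$ so that the distance from $\Theta_\nu(\xi_\nu)$ to $y$ is within $1/\nu$ of its infimum. Then $\lim_\nu\Theta_\nu(\xi_\nu)=y$, and \eqref{pointwise} shows that $y_n\to0$. By dominated convergence,
$$\lim_\nu\int\Theta_{\nu,n}=\int y_n\,d{\mathsf m}(y)\to0,$$
as required.
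\end{proof}

Together with Lemma \ref{complete}, proved below, this establishes Theorems \ref{main} and \ref{shape}.

\section{Appendix: Completions, and the non-spherical example}\label{appendix}

We use the following case of a theorem of Hsia, Kitaoka and Kneser \cite{hkk}. Let $N\geq2m+3$, and let $R$ be a positive definite integer $m\times m$ matrix whose minimum on $\Z^m\setminus\{0\}$ is sufficiently large in terms of $N$. If $Z^\tp Z=R$ has a solution in $N\times m$ matrices over the $p$-adic integers for every prime $p$, then it has a solution over $\Z$.

\begin{proof}[Proof of Lemma \ref{complete}]
Put $R:=\Sigma-\sum_lW_l^\tp W_l$. For fixed $M$, the least eigenvalue of $R$ tends to infinity with that of $\Sigma$, uniformly in $W$. We want an integer solution of $Z^\tp Z=4R$ with $N=5m$, for then $W^*:=Z/2$ is as required. It suffices to find $p$-adic solutions.

For every $p$ there is a vector $w$ of four $p$-adic integers with $w\cdot w=-1$. For odd $p$ this follows from Hensel's lemma. For $p=2$ take $w=(1,1,2,\sqrt{-7})$.

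In the $a^{\rm th}$ block of five coordinates, put $u_a:=(1,w)$ and $v_a:=(1,-w)$. Then $u_a\cdot u_b=v_a\cdot v_b=0$ for all $a,b$, while $u_a\cdot v_b$ is $2$ if $a=b$ and $0$ otherwise. The columns $Z_a:=u_a+\sum_bR_{ab}v_b$ therefore satisfy $Z_a\cdot Z_b=4R_{ab}$.
\end{proof}

Finally we give the lattice version of the example of Bourgain \cite{bourgain} and Graham \cite{graham}. It shows that Theorem \ref{main}(i) covers every configuration for which its conclusion can hold.

\begin{proposition}[Sphericity is necessary]
Let $P\subset\Z^m$ be finite and not spherical, and let $d\geq1$. There is a set $A\subset\Z^d$ of positive density such that, for every $q\geq1$, the set $D(A,P)$ omits infinitely many multiples of $q^2$.
\end{proposition}

\begin{proof}
The function $|p|^2$ does not agree on $P$ with an affine function. By linear algebra there are integers $c_j$ with
$$\sum_jc_j=0,\qquad\sum_jc_jp_j=0,\qquad b:=\sum_jc_j|p_j|^2\neq0.$$
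Every isometric copy $(y_j)$ of $\sqrt\lambda P$ then satisfies $\sum_jc_j|y_j|^2=\lambda b$.

Divide $\R/\Z$ into arcs of length $1/(4\sum_j|c_j|)$. For one of these arcs, the set $A$ of $y\in\Z^d$ with $\sqrt2|y|^2$ in the arc has positive density. If $\lambda\in D(A,P)$, then $\sqrt2\,b\lambda$ lies within $1/4$ of an integer. Since $\sqrt2\,bq^2$ is irrational, this fails for infinitely many multiples $\lambda$ of $q^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bourgain} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{fk} H. Furstenberg, Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978), 275--291.

\bibitem{fkw} H. Furstenberg, Y. Katznelson, B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey Theory, Springer, 1990, 184--198.

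\bibitem{graham} R. L. Graham, \emph{Recent trends in Euclidean Ramsey theory}, Discrete Math. 136 (1994), 119--127.

\bibitem{gt-linear} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem{gt-orbits} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540; erratum, 179 (2014), 1175--1183.

\bibitem{gtz} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{gmv} Y. Gutman, F. Manners, P. Varj\'u, \emph{The structure theory of nilspaces I}, J. Anal. Math. 140 (2020), 299--369.

\bibitem{hkk} J. S. Hsia, Y. Kitaoka, M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. 301 (1978), 132--141.

\bibitem{kkl} N. Kravitz, B. Kuca, J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

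\bibitem{kuca} B. Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, Adv. Math. 448 (2024).

\bibitem{leibman} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold}, Ergodic Theory Dynam. Systems 25 (2005), 215--225.

\bibitem{lmp26} A. Lott, \'A. Magyar, N. R. Ponagandla, \emph{Power-saving density bounds for $K$-point configurations in $\Z^d$}, arXiv:2609.13126.

\bibitem{lm} N. Lyall, \'A. Magyar, \emph{Weak hypergraph regularity and applications to geometric Ramsey theory}, Trans. Amer. Math. Soc. Ser. B 9 (2022), 160--207; arXiv:2301.11319.

\bibitem{lmp} N. Lyall, \'A. Magyar, H. Parshall, \emph{Spherical configurations over finite fields}, Amer. J. Math. 142 (2020), 373--404.

\bibitem{magyar1} \'A. Magyar, \emph{On distance sets of large sets of integer points}, Israel J. Math. 164 (2008), 251--263.

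\bibitem{magyar2} \'A. Magyar, \emph{$k$-point configurations in sets of positive density of $\Z^n$}, Duke Math. J. 146 (2009), 1--34.

\bibitem{sun} W. Sun, \emph{Spherical higher order Fourier analysis over finite fields IV: an application to the Geometric Ramsey Conjecture}, arXiv:2312.06649.

\bibitem{tao} T. Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's theorem}, Electron. J. Combin. 13 (2006), R99.

\bibitem{tz} T. Tao, T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016, Paper No. 13.

\bibitem{ziegler} T. Ziegler, \emph{Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$}, J. Anal. Math. 99 (2006), 249--266.

\end{thebibliography}

\end{document}
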